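\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, stmaryrd, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\widetilde{\mathbf{A}}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frako}{\mathfrak{o}}
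\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\la}{\mathrm{la}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\title{The Cherbonnier-Colmez property for $p$-adic Lie towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\tX \to X$ be a $p$-adic Lie tower over a smooth rigid analytic space, containing the $p$-power roots of unity. We show that the Cherbonnier-Colmez theorem holds for this tower locally on $X$, with locally analytic vectors as imperfect period rings, if and only if the geometric Sen map is everywhere injective. In that case, locally analytic decompletion and the vanishing of higher locally analytic vectors hold integrally and in characteristic $p$. This applies to Lubin-Tate towers and to all local and global Shimura varieties. We also obtain fields of norms in higher dimension.
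\end{abstract}

\section{Introduction}

Let $K$ be a $p$-adic field and let $\Gamma$ be the Galois group of its cyclotomic tower. The theorem of Cherbonnier and Colmez \cite{cc} provides an equivalence
\[
\{\text{$\Zp$-representations of $G_K$}\} \cong \{\text{\'etale $(\varphi,\Gamma)$-modules over $\bA^\dagger$}\}
\]
for a certain ring $\bA^\dagger$ of overconvergent series. Over the much larger ring $\tA^\dagger$ of overconvergent Witt vectors, such an equivalence exists for any perfectoid Galois tower \cite{kl1}. The difficulty is to descend to a subring on which the group acts analytically.

Now replace $K$ by a smooth rigid space $X$, and the cyclotomic tower by a torsor $\tX \to X$ under a compact $p$-adic Lie group $G$. The descent is known for toric towers \cite{ab, kl2, dmy}, and Kedlaya's work on the Hochschild-Serre property \cite{kedlaya} was designed to supply the cohomological input for it. Kedlaya and Liu expected it for a wide class of $p$-adic Lie towers, and singled out the Lubin-Tate towers \cite[Introduction]{kl2}. Following \cite{bc16, berger, porat2}, we take for $\bA^\dagger$ the ring of locally analytic vectors in $\tA^\dagger$, in place of the imperfect rings defined in \cite{kl2}. We say that the tower has the \emph{CC (Cherbonnier-Colmez) property} if every $\Zp$-local system on $X$ gives rise to a $(\varphi,G)$-module over this ring.

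Our main result (Theorem~\ref{T:main}) is that \emph{a tower containing the $p$-power roots of unity has the CC property, locally on $X$, if and only if its geometric Sen map is injective at every point}. For such towers we prove more: over the tilt, over the integral overconvergent rings, and over the period rings attached to closed intervals, every equivariant vector bundle descends to its locally analytic vectors and has no higher locally analytic vectors. If the image of the Sen map is complementary to a Lie subalgebra, we also show that a corresponding quotient of the tower tilts to the completed perfection of an affinoid space (Theorem~\ref{T:norms}).

With $p$ inverted, decompletion by locally analytic vectors has been developed by Berger and Colmez \cite{bc16}, Porat \cite{porat1}, Pan \cite{pan}, Rodr\'iguez Camargo \cite{rc1}, and Ansch\"utz, Le Bras, Rodr\'iguez Camargo and Scholze \cite{alrs}. Qiu and Yu \cite{qy} showed that decompletion over $\hO$ forces the Sen condition, and our proof of necessity is theirs. Much less was known without inverting $p$. Berger and Rozensztajn \cite{br1, br2} treated fields in characteristic $p$. Porat \cite{porat2} proved descent in mixed characteristic under Tate-Sen axioms, and the vanishing theorem when in addition $\Lie G$ is abelian; see \cite{hauck} for further foundations. We do not assume that $\tX$ is perfectoid, so this has to be established along the way. It was predicted in \cite[Conjecture~3.3.5]{rc1}, and proved stalkwise by He \cite{he} and for covers of abelian varieties in \cite{bch}.

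The obstacle is that no Lie algebra acts in characteristic $p$, while reduction of the characteristic $0$ theory loses an uncontrolled power of $p$. We instead prove a statement of the same type as \cite[Theorem~4.1]{kedlaya}: if $g-1$ is invertible on a module for one suitable $g$, then cohomology vanishes in \emph{all} degrees. Here $g$ is the approximate monodromy along the flow of a vector field. Dimension shifting along $\dim X$ such flows then moves the higher locally analytic vectors into degrees greater than $\dim X$, where there is no cohomology. Frobenius carries the resulting estimate to all of the period rings.

\section{Analytic vectors}
\label{sec:analytic}

We start with the formal part of the argument, which reduces decompletion to a single estimate in characteristic $p$. All group cohomology is continuous.

\begin{defn}
A \emph{valued module} is a $\Zp$-module $V$, complete for a valuation $v$, such that $v(px) \geq v(x) + r$ for some $r > 0$. Groups act on valued modules continuously and isometrically, and cochains carry the infimum valuation. Put $V_{\geq a} = \{x : v(x) \geq a\}$. A \emph{sum of shifts} of $V$ is a completed direct sum of copies of $V$, the valuation on each copy being shifted by a constant. Two valued $G$-modules \emph{agree to order $N$} if their systems $(V_{\geq a}/V_{\geq a+N})_{a \in \mathbb{R}}$, with the transition maps, are equivariantly isomorphic.

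A complex of valued modules is \emph{$c$-exact} in degree $i$ if every $i$-cocycle $z$ equals $dy$ with $v(y) \geq v(z) - c$. A valued $G$-module is \emph{$c$-acyclic} if its cochain complex is $c$-exact in all positive degrees, and \emph{totally $c$-acyclic} if this also holds in degree $0$. Both properties pass to sums of shifts. As in \cite{kedlaya}, a module has \emph{totally trivial cohomology} if its cohomology vanishes in all degrees.
\end{defn}

\begin{lemma} \label{L:perturb}
Let $N > c$. A complex is $c$-exact in all degrees $\geq i_0$ if and only if for each $z$ of degree $\geq i_0$ with $v(z) \geq a$ and $v(dz) \geq a+N$, there exists $y$ with $v(y) \geq a-c$ and $v(z - dy) \geq a+N-c$. In particular, if two modules agree to order $N$ and one is (totally) $c$-acyclic, so is the other.
\end{lemma}
\begin{proof}
Given $c$-exactness, write $dz = dz'$ with $v(z') \geq a+N-c$, then write $z - z' = dy$. Conversely, given a cocycle $z$, apply the condition to $z$, then to $z - dy$, and so on; each step gains $N-c$.
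\end{proof}

The converse works one degree at a time. Hence for a torsion-free compact $p$-adic Lie group, cochain complexes are $0$-exact in degrees above the dimension.

\begin{defn}
Let $U$ be a uniform pro-$p$ group with ordered basis $g_1,\dots,g_n$, and use the coordinates $x \mapsto g_1^{x_1} \cdots g_n^{x_n}$. For $0 < \lambda < r$, let $C^\lambda(U,V)$ be the space of functions $f = \sum_\alpha f_\alpha \binom{x}{\alpha}$ from $U$ to $V$ with $v(f_\alpha) - \lambda|\alpha| \to \infty$. Its valuation is $v_\lambda(f) = \inf_\alpha (v(f_\alpha) - \lambda |\alpha|)$.

Put $b_j = g_j - 1$, so that $f_\alpha$ is the integral of $f$ against $b^\alpha$. If $\frakm$ is the maximal ideal of $\Zp\llbracket U \rrbracket$, then $\frakm^k$ consists of the sums $\sum c_\alpha b^\alpha$ with $v_p(c_\alpha) + |\alpha| \geq k$ \cite[Chapter~7]{ddms}. Thus a translation or an automorphism of $U$ acts by
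\begin{equation} \label{eq:matrix}
\binom{x}{\alpha} \mapsto \sum_\beta c_{\alpha\beta} \binom{x}{\beta}, \qquad v_p(c_{\alpha\beta}) \geq |\beta| - |\alpha|.
\end{equation}
If $U$ acts on $V$, it therefore acts on $C^\lambda(U,V)$ by $(gf)(h) = g(f(g^{-1}h))$, and the invariants are orbit maps.

For a compact $p$-adic Lie group $G$ acting on $V$, put
\[
\mathrm{R}^i_{\la} V = \varinjlim_{U,\lambda} H^i(U, C^\lambda(U,V)), \qquad V^{\la} = \mathrm{R}^0_{\la} V \subseteq V,
\]
where $U$ runs over open uniform subgroups and $\lambda \to 0$. Over $\Qp$ these are the usual locally analytic vectors, by Amice's theorem; over $\Fp$ they are the super-H\"older vectors (see \cite{porat2}).

Finally, suppose $U = H \rtimes \Gamma$ with $H$ uniform and $\Gamma \cong \Zp$. Then $U$ acts on $C^\lambda(H,V)$ through its action on $H = U/\Gamma$, and we put $C^{(\lambda,\mu)}(U,V) = C^\mu(\Gamma, C^\lambda(H,V))$. A \emph{weight} $w$ for $U$ is either a number $\lambda$ or such a pair. The spaces $C^{w/p^k}(U,V)$ are cofinal with the spaces $C^\lambda(U,V)$.
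\end{defn}

We record three elementary facts. First, $x$ is locally analytic if and only if the valuations on $\frakm^k x$ grow at least linearly in $k$, and this condition is independent of $U$. Second, bounded equivariant bilinear maps preserve locally analytic vectors, because $\binom{x}{\alpha}\binom{x}{\beta}$ is an integral combination of binomials of degree at most $|\alpha|+|\beta|$. Third, if $u$ is a locally analytic element of a Banach ring and $v(u-1) > 0$, then $u^{-1}$ is locally analytic, because $v_\lambda(u-1) > 0$ for small $\lambda$.

\begin{lemma} \label{L:agree}
Let $V'$ be a valued $U$-module killed by $p$.
\begin{enumerate}
\item[(a)] If $V$ agrees to order $N$ with a sum of shifts of $V'$, and $N + \max(w) \leq r$, then $C^w(U,V)$ agrees to order $N$ with a sum of shifts of $C^w(U,V')$.
\item[(b)] If $U = H \rtimes \Gamma$ and $\Gamma$ acts trivially on $H/H^p$, then the $U$-module $C^\lambda(H,V')$ agrees to order $\lambda$ with a sum of shifts of $V'$.
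\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:matrix}, the matrix entries divisible by $p$ raise valuations on $C^w(U,V)$ by at least $r - \max(w)$, so they are invisible to order $N$. The other entries act through the transition maps. This gives (a). For (b), note that $U$ acts trivially on the graded ring of $\Fp\llbracket H \rrbracket$.
\end{proof}

\begin{prop} \label{P:formal}
Let $G$ act on a perfect uniform Banach ring $R$ of characteristic $p$, with its spectral valuation. Assume that:
\begin{enumerate}
\item[$(*)$] $G$ has arbitrarily small open uniform subgroups $U$ for which $C^w(U,R)$ is $c$-acyclic for some $w$ and $c$ (depending on $U$).
\end{enumerate}
Let $S$ be a Tate Banach ring with $G$-action which agrees to some positive order with a sum of shifts of $R$. Let $M$ be a finite projective $S$-module with a continuous semilinear action of an open subgroup of $G$.
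\begin{enumerate}
\item[(a)] The subgroup $M^{\la}$ is dense in $M$, and $\mathrm{R}^i_{\la} M = 0$ for $i > 0$.
\item[(b)] The $S^{\la}$-module $M^{\la}$ is finite projective, and $S \otimes_{S^{\la}} M^{\la} \cong M$. No proper $S^{\la}$-submodule of $M^{\la}$ generates $M$ over $S$.
\end{enumerate}
\end{prop}
\begin{proof}
The map $f \mapsto f^{1/p^k}$ is an equivariant bijection $C^w(U,R) \to C^{w/p^k}(U,R)$ dividing valuations by $p^k$, so its target is $(c/p^k)$-acyclic. By Lemmas~\ref{L:perturb} and~\ref{L:agree}(a), $C^{w'}(U,S)$ is $1$-acyclic for $w' = w/p^k$ and $k$ large.

Give $M$ the quotient valuation for a surjection $\pi: S^l \to M$, and choose a section $\iota$ which lowers valuations by at most $\delta$. Fix $N > \delta+1$. If $U$ is small enough, it acts isometrically on $M$, and it commutes with $\pi$ and $\iota$ up to operators raising valuations by $N$. Let $z$ be a cocycle of positive degree in $C^{w'}(U,M)$ with $v(z) \geq a$. Lemma~\ref{L:perturb} applied to $\iota z$ gives $y$ with $v(y) \geq a - \delta - 1$ and $v(z - d\pi y) \geq a + N - \delta - 1$. Iterating, we see that $C^{w'}(U,M)$ is $(\delta+1)$-acyclic. This proves the vanishing in (a).

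Given $x \in M$, we may shrink $U$ so that the constant function $x$ has $v(dx) \geq N$. Then $dx = dy$ with $v(y) \geq N - \delta - 1$, and $x - y$ is the orbit map of the locally analytic vector $x - y(1)$. Since $N$ is arbitrary, $M^{\la}$ is dense.

By density, there is a surjection $f: S^l \to M$ given by elements of $M^{\la}$; take any such. By (a) for $\Hom_S(M,S^l)$, we may approximate a section of $f$ by a locally analytic map $s$. Then $s(fs)^{-1}$ is a locally analytic section. Hence $f$ induces a split surjection $(S^{\la})^l \to M^{\la}$, and (b) follows.
\end{proof}

\section{Towers and period rings}

We next describe the towers under consideration.

\begin{hypothesis} \label{H:tower}
Let $K$ be a field of mixed characteristic $(0,p)$ which is either perfectoid and contains $\mu_{p^\infty}$, or complete discretely valued with perfect residue field. Let $K_\infty$ be the completion of $K(\mu_{p^\infty})$. Let $X$ be a smooth rigid space of pure dimension $d$ over $K$. Let $\tX \to X$ be a pro-\'etale torsor under a compact $p$-adic Lie group $G$, viewed as a diamond. Assume that $\tX/H = X_{K_\infty}$ for a closed normal subgroup $H$ (so $H = G$ in the perfectoid case).

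Fix a generator $\epsilon$ of $\Zp(1)$, put $\varpi = \epsilon - 1 \in K_\infty^\flat$, and normalize $v(\varpi) = 1$. Almost mathematics refers to the ideal $(\varpi^{1/p^\infty})$.
\end{hypothesis}

\begin{defn}
The \emph{geometric Sen map} of the $H$-torsor $\tX \to X_{K_\infty}$ is an $\hO$-linear map
\[
\Theta: T_X \otimes \hO \to \Lie H \otimes_{\Qp} \hO
\]
over $\tX$, constructed in \cite{pan} and \cite[Theorem~3.3.4]{rc1}. (Its dual is often used instead, in which case our injectivity becomes surjectivity.) We use the following properties from those sources.
\begin{enumerate}
\item[(S1)] It is compatible with pullback, base extension, and change of group.
\item[(S2)] For the Kummer torsor of a unit $u$, we have $\Theta(\partial) = \partial u/u$.
\item[(S3)] Its image annihilates the locally analytic sections of $\hO$ on the torsor.
\end{enumerate}
\end{defn}

\begin{defn}
We say $X$ is \emph{small} if it is affinoid and has a map $(t_1,\dots,t_d)$ to the torus which is a composition of rational localizations and finite \'etale maps. Adjoining the $p$-power roots of the $t_i$ to $X_{K_\infty}$ then gives the affinoid perfectoid \emph{toric tower}, with group $\Delta = \Zp^d$ generated by $\tau_1,\dots,\tau_d$. Its compositum $Y$ with $\tX$ is affinoid perfectoid by almost purity. Let $B$ be the tilt of its ring of functions.

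A \emph{framing} of the tower is a $\Qp$-linear map $\ell: \Lie H \to \Qp^d$ such that $\ell \circ \Theta$ is an isomorphism everywhere on $\tX$.
\end{defn}

\begin{defn} \label{D:period}
Suppose that $\tX$ is affinoid perfectoid, with ring $R^\sharp$ and tilt $R$. For $r > 0$, let $\tA^r$ be the ring of Witt vectors $\sum_{i \geq 0} p^i [x_i] \in W(R)$ with $v(x_i) + ir \to \infty$, with the valuation $v_r = \inf_i (v(x_i) + ir)$. For $r' \geq r$, let $\tA^{[r,r']}$ be the completion of $\tA^r[1/p]$ for $\min(v_r, v_{r'})$; see \cite[\S 5.1]{kl1}. The \emph{period rings} of the tower are $R$, $R^\sharp$, $\tA^r$, and $\tA^{[r,r']}$.

Each of them agrees to a positive order with a sum of shifts of $R$. For $R^\sharp$, use $x \mapsto x^\sharp$. For the last two, use the maps $x \mapsto p^i[x]$, which are additive to order $r$. We say the tower is \emph{analytically decompleting} if the conclusions of Proposition~\ref{P:formal} hold for all period rings $S$ and all $M$.
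\end{defn}

\begin{defn}
Put $\tA^\dagger = \bigcup_r \tA^r$ and $\bA^\dagger = \bigcup_r (\tA^r)^{\la}$. By \cite[Theorem~8.5.3]{kl1}, finite free $\Zp$-local systems on $\tX$ are equivalent to finite projective $\tA^\dagger$-modules with an isomorphism to their $\varphi$-pullback. Apply this also to $\tX \times G$. We find that local systems on $X$ correspond to such modules with a commuting semilinear $G$-action which is continuous on a model $M_r$ over $\tA^r$ for large $r$.

A local system is \emph{overconvergent} if $M_r^{\la}$ generates $M_r$ for large $r$. The tower has the \emph{CC property} if it is affinoid perfectoid and every local system on $X$ is overconvergent. An \emph{\'etale $(\varphi,G)$-module} over $\bA^\dagger$ is defined as over $\tA^\dagger$, except that we require a $G$-stable finite projective model over some $(\tA^r)^{\la}$ whose elements are locally analytic in its base extension to $\tA^r$.
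\end{defn}

\section{Totally trivial cohomology along a flow}
\label{sec:flow}

We now verify $(*)$ over a perfectoid base.

\begin{hypothesis} \label{H:flow}
Throughout \S\ref{sec:flow}, assume that $K$ is perfectoid, $X$ is small, and $\ell$ is a framing. Put
\[
\lambda = 1 - p^{-2}, \qquad c_1 = (d+1)^2(p^3+2),
\]
and fix an integer $L$ such that $N = \lambda p^L$ exceeds $(d+1)c_1 + 2$. Put $\frako = \Fp[\varpi^{1/p^\infty}]/(\varpi^N)$.

Choose a basis $e_1,\dots,e_n$ of $\frakg = \Lie G$ whose last $n-d$ members span $\ker \ell$. For each $i \leq d$ there is a section $\xi_i$ of $T_X \otimes \hO$ over $\tX$ with $\Theta(\xi_i) = e_i + \sum_{j>d} a_{ij} e_j$. The $a_{ij}$ are bounded, so after dividing $e_{d+1},\dots,e_n$ by a power of $p$ we have $|a_{ij}| \leq |p|^L$. After multiplying the whole basis (and the $\xi_i$) by a power of $p$, its span $\frakg_0$ satisfies $[\frakg_0,\frakg_0] \subseteq p^{L+2}\frakg_0$, and the $G_k = \exp(p^k \frakg_0)$ for $k \geq 0$ are open uniform subgroups of $G$. Put $X_k = \tX/G_k$.
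\end{hypothesis}

The logarithm identifies $G_k/G_{2k}$ with $p^k\frakg_0/p^{2k}\frakg_0$. In the next three lemmas, $C$ is any complete algebraically closed extension of $K$. Implied constants are independent of $C$, of $k$, and of the torsor. We write $\kappa_u$ for the Kummer character of a unit $u$.

\begin{lemma} \label{L:sen}
Consider a $G_k$-torsor on the torus $\TT = \{|t| = 1\}$ over $C$, whose monodromy modulo $G_{2k}$ is $p^k \sum_j \kappa_{u_j} e_j$ for some units $u_j$. For $k$ large,
\[
\Theta(t\partial_t) \equiv p^k \sum_j \frac{t \partial_t u_j}{u_j} e_j \pmod{p^{2k - O(1)}}.
\]
\end{lemma}
\begin{proof}
Fix a faithful representation $\rho$ of $\frakg$; for large $k$, it integrates to $G_k$ and is trivial there modulo $p^{k-O(1)}$. Pass to the compositum with the toric tower. The Tate-Sen approximation procedure (\cite[\S 3]{faltings}, \cite[\S 3.2]{bc08}) gives a matrix $Z$ over this compositum and a matrix $T$ over $C\langle t^{\pm 1} \rangle$ with
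\[
g(Z) = \rho(g)^{-1} Z, \qquad \tau(Z) = Z \exp(T), \qquad Z - 1 \equiv T \equiv 0 \pmod{p^{k-O(1)}}.
\]
(The loss is bounded because the procedure uses only almost purity, and the invertibility of $\tau - 1$ up to $\zeta_p - 1$ on monomials with nonintegral exponent.) The entries of $Z$ are locally analytic, so (S1)--(S3) give $\rho(\Theta(t\partial_t)) = ZTZ^{-1}$. This is congruent to $T$ modulo $p^{2k-O(1)}$.

Reducing the coboundary of $Z$ to the same precision gives
\[
p^k \sum_j \rho(e_j) [\kappa_{u_j}] = T [\kappa_t]
\]
for classes in $H^1(\TT, \hO^+/p^{2k-O(1)})$. By the toric computation of \cite[Lemma~5.5]{scholze1}, $H^1(\TT,\hO^+)$ is free over $\calO^+(\TT)$ on $[\kappa_t]$ up to torsion killed by $p^2$. Moreover, $[\kappa_u] = (t\partial_t u/u)[\kappa_t]$ in $H^1(\TT,\hO)$, since the Hodge-Tate map takes $\kappa_u$ to $d\log u$. Comparing coefficients proves the claim.
\end{proof}

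Write $\DD(s)$ for the disc $|z| \leq |p|^s$. Put $D_m = \DD(m + \frac{p}{p-1})$. The function $u = \exp(z/p^m)$ identifies $D_m$ with the disc $D = \{|u-1| \leq |p|^{p/(p-1)}\}$, which does not depend on $m$.

\begin{lemma} \label{L:linear}
For each integer $s$ there exists $m_0$ with the following property. Consider a $G_0$-torsor on $\DD(s)$ over $C$, with a point over the origin at which $\Theta(\partial_z) \equiv e_i \pmod{p^L}$. For $m \geq m_0$, the monodromy of $D_m$ modulo $G_{m+L}$ is $\exp(p^m \kappa_u e_i)$.
\end{lemma}
\begin{proof}
A character of order dividing $p^j$ of the fundamental group of a closed disc is the Kummer character of a unit with value $1$ at the origin. If we shrink the radius by the factor $|p|^{j+2}$, this unit becomes $1$ modulo $p^{j+2}$, hence a $p^j$-th power. Apply this to $G_0/G_1$ and to $G_{\lceil k/2 \rceil}/G_k$. By induction, the monodromy of $\DD(a_k)$ lies in $G_k$, where
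\[
a_1 = s+3, \qquad a_k = a_{\lceil k/2 \rceil} + \lfloor k/2 \rfloor + 2 = k + O(\log k).
\]

Take $k = \lceil 2m/3 \rceil$. On $\DD(a_k)$, write the monodromy modulo $G_{2k}$ as $p^k \sum \kappa_{u_j} e_j$ with $u_j(0) = 1$. Let $\sum \theta_j e_j$ be the value of $\Theta(\partial_z)$ at the given point. Lemma~\ref{L:sen} with $t = 1 + z/p^{a_k}$ gives $\theta_j \equiv p^k u_j'(0)$ modulo $p^{2k - a_k - O(1)}$. On $D_m$, the Taylor expansion gives $\log u_j \equiv u_j'(0) z$ modulo $p^{2(m - a_k)}$. Thus on $D_m$,
\[
\log u_j \equiv p^{-k} \theta_j z \pmod{p^{2m/3 - O(\log m)}}.
\]
For $m$ large, this exponent exceeds $m - k + L + 2$. Since $\theta_j \equiv \delta_{ij}$ modulo $p^L$, it follows that $u_j$ equals $u^{\delta_{ij} p^{m-k}}$ times a $p^{m-k+L}$-th power. As $m + L \leq 2k$, this is the claim.
\end{proof}

The next calculation is modeled on \cite[Example~5.4]{kedlaya}. It is where the choice $1/p < \lambda < 1$ matters. Recall that $\calO^{\flat+}/\varpi^N$ is an \'etale sheaf, since a power of Frobenius identifies it with a quotient of $\calO^+/p$.

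\begin{lemma} \label{L:disc}
Let $M$ be an $\frako[y]$-module which is free over $\frako$. View it as a local system on $D$ over $C$ with monodromy $(1 + \varpi^\lambda y)^{\kappa_u}$. Then $\varpi^{p^3+2} y^{p^{L+3}}$ kills $H^q(D, M \otimes_{\frako} \calO^{\flat+}/\varpi^N)$ for all $q$.
\end{lemma}
\begin{proof}
The Kummer torsor of $D$ is affinoid perfectoid. Its tilt has ring $Q = C^\flat\langle s^{1/p^\infty} \rangle$, where $u = 1 + \varpi s$, and the generator $\tau$ of $\Zp$ acts by $u \mapsto \epsilon u$. So the cohomology is almost that of $\tau - 1$ on $M \otimes Q^\circ/\varpi^N$.

Put $Q_0 = \calO_{C^\flat}\langle s \rangle$ and $Q' = \widehat{\bigoplus}_\alpha u^\alpha Q_0$, where $\alpha$ runs over $\ZZ[1/p] \cap [0,1)$. Expanding $s^\alpha = \varpi^{-\alpha}(u-1)^\alpha$ shows that $\varpi Q^\circ \subseteq Q' \subseteq Q^\circ$. It therefore suffices to show that $\varpi^{p^3} y^{p^{L+3}}$ kills the kernel and cokernel of $\tau - 1$ on each $M \otimes u^\alpha Q_0/\varpi^N$.

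Write $(1 + \varpi^\lambda y)\epsilon^\alpha - 1 = \varpi^e y'$. For $\alpha = 0$ we take $e = \lambda$ and $y' = y$. For $\alpha \neq 0$ we take $e = v(\epsilon^\alpha - 1) \leq 1/p$, and then $y'$ is a unit. Since $\tau^{p^3}(s) = s + \varpi^{p^3-1} u$ and $p^3 e \leq p^3 - 2$, on this summand we have
\[
\tau^{p^3} - 1 = \varpi^{p^3 e}\bigl((y')^{p^3} + \varpi w\bigr)
\]
for an operator $w$ commuting with $y$ and $\tau$. The $p^L$-th power of the factor in parentheses is $(y')^{p^{L+3}}$. So $\varpi^{p^3} y^{p^{L+3}}$ is a multiple of $\tau - 1$ in a commutative ring of operators.
\end{proof}

\begin{defn}
Let $M$ be an $\frako[y_1,\dots,y_n]$-module which is free over $\frako$. For $m \geq L$, let $G_m$ act on $M$ through $G_m/G_{m+L}$, with $\exp(p^m e_j)$ acting as $1 + \varpi^\lambda y_j$. Put
\[
\calH^q(M) = H^q(X_m, M \otimes_{\frako} \calO^{\flat+}/\varpi^N).
\]
This is almost isomorphic to $H^q(G_m \times \Delta, M \otimes B^\circ/\varpi^N)$. It is almost zero for $q > d$, because $G_m$ contributes no higher cohomology by almost purity, while $\Delta$ has cohomological dimension $d$.
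\end{defn}

\begin{prop} \label{P:flow}
There is an integer $l$ such that for all large $m$, all $M$, all $q$, and $i = 1,\dots,d$, the element $\varpi^{c_1} y_i^l$ kills $\calH^q(M)$.
\end{prop}
\begin{proof}
We may assume $q \leq d$. Functions from finite level are dense in $\hO(Y)$. So by approximating $\xi_i$, we find a finite \'etale Galois cover $Z \to X_0$ below $Y$ and a vector field $\partial$ on $Z$ with $\Theta(\partial) \equiv e_i \pmod{p^L}$ everywhere on $Y$. For some $s$, the series $\exp(z\partial)$ converges and defines a flow $a: Z \times \DD(s) \to Z$. Take $m \geq m_0$ as in Lemma~\ref{L:linear}.

Let $M'$ be the $G_0$-module induced from $M$, so that $\calH^q(M) = H^q(X_0, M' \otimes \calO^{\flat+}/\varpi^N)$. Since $G_0$ centralizes $G_m/G_{m+L}$, the restriction of $M'$ to $G_m$ is a sum of copies of $M$. Consider the sheaf $\mathcal{F} = a^* M' \otimes \calO^{\flat+}/\varpi^N$ on $Z \times D_m$, and let $\pi$ be the projection to $Z$.

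The stalk of $R^j \pi_* \mathcal{F}$ at a geometric point is the cohomology of the geometric fiber \cite[Proposition~2.6.1]{huber}. Up to almost isomorphism, we may replace the point by its rank one generization. The fiber is then $D_m$ over some $C$, and by (S1) and Lemma~\ref{L:linear} we are in the situation of Lemma~\ref{L:disc} with $y = y_i$. Thus $\omega = \varpi^{p^3+2} y_i^{p^{L+3}}$ kills every $R^j\pi_* \mathcal{F}$. By the Leray spectral sequence, $\omega^{d+1}$ kills $H^q(Z \times D_m, \mathcal{F})$ for $q \leq d$.

The flow $a$ restricts to the identity on the zero section. Hence $H^q(Z, M' \otimes \calO^{\flat+}/\varpi^N)$ is a direct summand of $H^q(Z \times D_m, \mathcal{F})$. By the Hochschild-Serre spectral sequence for $Z \to X_0$, the element $\omega^{(d+1)^2}$ kills $\calH^q(M)$.
\end{proof}

It is essential here that $c_1$ depends only on $p$ and $d$, since this allowed us to choose $N$ larger than $c_1$. The dimension shifting below uses a version of the exact sequence relating distributions, the Robba ring, and locally analytic functions on $\Zp$ \cite{colmez}.

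\begin{theorem} \label{T:geometric}
Under Hypothesis~\ref{H:flow}, $\tX$ is affinoid perfectoid with tilt $R = B^\Delta$. For all large $m$, the $G_m$-module $C^\lambda(G_m,R)$ is $c$-acyclic for some $c$.
\end{theorem}
\begin{proof}
Use the ordered basis $g_j = \exp(-p^m e_j)$ of $G_m$. Commutators in $G_m$ are $p^{L+2}$-th powers, so $b_j b^\beta \equiv b^{\beta + 1_j}$ modulo $\frakm^{|\beta| - 1 + p^{L+2}}$ in $\Fp\llbracket G_m \rrbracket$. Modulo $\varpi^N$, translation by $g_j^{-1}$ therefore acts on the basis $\varpi^{\lambda|\alpha|}\binom{x}{\alpha}$ as $1 + \varpi^\lambda y_j$, where $y_j$ lowers $\alpha_j$ by one. That is,
\begin{equation} \label{eq:reduction}
C^\lambda(G_m,B)_{\geq 0}/\varpi^N = M_0 \otimes B^\circ/\varpi^N, \qquad M_0 = \bigotimes_{j=1}^n \frako[y_j^{\pm 1}]/y_j \frako[y_j].
\end{equation}
For $i \leq d$, obtain $M_i$ from $M_0$ by replacing the first $i$ factors with $y_j \frako[y_j]$. We have exact sequences
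\[
0 \to M_i \to M_i[y_i^{-1}] \to M_{i-1} \to 0.
\]
By Proposition~\ref{P:flow}, $\varpi^{c_1}$ kills all cohomology of the middle terms. For $q > 0$ the group $\calH^{q+d}(M_d)$ is almost zero, so $\varpi^{dc_1+1}$ kills $\calH^q(M_0)$. Since $N > dc_1 + 2$, the iteration of Lemma~\ref{L:perturb} shows that $C^\lambda(G_m,B)$ is $c$-acyclic for $G_m \times \Delta$, for some $c$.

By Frobenius, $C^{\lambda/p^k}(G_m,B)$ is $(c/p^k)$-acyclic. The direct limit over $k$ of the unit balls of these modules, taken modulo $\varpi$, is almost isomorphic to $\Cont(G_m, B^\circ/\varpi)$. By Shapiro's lemma, $H^q(\Delta, B^\circ/\varpi)$ is almost zero for $q > 0$, and hence so is $H^q(\Delta,B^\circ)$.

The same then holds for every open subgroup $\Delta'$, because $\Fp[\Delta/\Delta']$ is a successive extension of trivial modules. In particular, the union of the rings $B^{\Delta'}$ is dense in $B$. Also $H^1(\Delta/\Delta', B^{\Delta'}) = 0$, so $B^{\Delta'}$ is free over $\Fp[\Delta/\Delta']$ and the trace to $R$ is surjective. If a nontrivial element of the $p$-group $\Delta/\Delta'$ acted trivially modulo a maximal ideal of $B^{\Delta'}$, that ideal would contain all traces. So there is no such element, and $B^{\Delta'}$ is finite \'etale Galois over $R$. Thus $Y^\flat$ is a $\Delta$-torsor over an affinoid perfectoid space with ring $R$, and this space represents $\tX = Y/\Delta$.

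Now $\calH^q(M_0)$ is almost isomorphic to $H^q(G_m, M_0 \otimes R^\circ/\varpi^N)$. The last assertion follows by applying Lemma~\ref{L:perturb} once more.
\end{proof}

\section{The cyclotomic direction}
\label{sec:cyclotomic}

We now verify $(*)$ over a discretely valued base. One more direction must be treated, and here the toric tower takes the place of the flow.

\begin{hypothesis}
Throughout \S\ref{sec:cyclotomic}, assume that $K$ is discretely valued, $X$ is small, and the tower is framed. Theorem~\ref{T:geometric} applied over $K_\infty$ shows that $\tX$ is affinoid perfectoid, with tilt $R$. It also gives arbitrarily small open uniform subgroups $H_m$ of $H$ such that $C^\lambda(H_m,R)$ is $c$-acyclic, where $\lambda = 1 - p^{-2}$. Fix one of them.

Let $\chi$ be the cyclotomic character. Choose $\gamma \in G$ with $\chi(\gamma) \neq 1$, so close to $1$ that $\chi(\gamma) \equiv 1 \pmod{p^3}$ and $\gamma$ normalizes $H_m$ and centralizes $H_m/H_{m+2}$. Put $\Gamma = \gamma^{\Zp}$. The groups $U = H_m \rtimes \Gamma$ are uniform, open, and arbitrarily small. Replacing $X$ by $\tX/U$ and $K$ by a finite extension, we assume $G = U$, so that $\Gamma$ is the Galois group of the cyclotomic tower of $K$.
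\end{hypothesis}

\begin{defn}
Let $V$ be a valued $\Fp$-module with an action of a group $\Sigma$ mapping to $\Gamma$. Let $E^\mu(V)$ be the space of series $\sum_{j \in \ZZ} v_j b^j$ with $v(v_j) + \mu j \to \infty$ as $|j| \to \infty$, with valuation $\inf_j (v(v_j) + \mu j)$. An element of $\Sigma$ lying over $\gamma^x$ acts on the coefficients and multiplies by $(1+b)^{-x}$. Note that $E^\mu(V)$ is a Banach space over $\Fp((b))$ with a linear action.
\end{defn}

\begin{lemma} \label{L:transfer}
Let $\Sigma$ be a torsion-free compact $p$-adic Lie group mapping to $\Gamma$, acting on a perfect uniform Banach ring $V$. Suppose that $E^\mu(V)$ has totally trivial cohomology. If $V'$ is killed by $p$ and agrees to positive order with a sum of shifts of $V$, then for $k$ large, $E^{\mu/p^k}(V')$ is totally $c'$-acyclic for some $c'$.
\end{lemma}
\begin{proof}
By the open mapping theorem over $\Fp((b))$, the module $E^\mu(V)$ is totally $c''$-acyclic for some $c''$. Taking $p^k$-th roots of coefficients shows that $E^{\mu/p^k}(V)$ is totally $(c''/p^k)$-acyclic. Now apply Lemma~\ref{L:perturb}.
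\end{proof}

Put $F_s = \Fp((\varpi^{1/p^s}))$, and let $F$ be the completion of $\bigcup_s F_s$.

\begin{lemma} \label{L:field}
For all $\mu \in \lambda p^{\ZZ}$, the operator $\gamma - 1$ is bijective on $E^\mu(F)$.
\end{lemma}
\begin{proof}
Write $\chi(\gamma^{-1}) = 1 + qa$ with $q \geq p^3$ a power of $p$ and $a \in \Zp^\times$. By Frobenius, we may assume $\mu = \lambda q$. We use the topological decomposition
\[
F = F_0 \oplus \widehat{\bigoplus_{s \geq 1}} \bigoplus_{i=1}^{p-1} \epsilon^{i/p^s} F_{s-1}.
\]
On $F_s$, the operator $\gamma^{-1} - 1$ raises valuations by at least $(q-1)/p^s$. Since $\lambda q < q-1$, on $E^\mu(F_0)$ it equals $b$ plus a strictly smaller operator. On $E^\mu(\epsilon^{i/p^s} F_{s-1})$ it equals $\epsilon^{iqa/p^s} - 1$ plus a strictly smaller operator, because $q/p^s$ is less than both $\lambda q$ and $(q-1)/p^{s-1}$. So it is invertible on each summand, with an inverse lowering valuations by at most $\lambda q$.
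\end{proof}

\begin{lemma} \label{L:toric}
For all sufficiently small $\mu \in \lambda p^{\ZZ}$, the module $E^\mu(R)$ has totally trivial $U$-cohomology.
\end{lemma}
\begin{proof}
Let $Q$ be the tilted ring of the toric tower, and put $\Sigma = \Delta \rtimes \Gamma$. Applying almost purity to the two projections of $Y$, we get $H^q(U,E^\mu(R)) = H^q(\Sigma, E^\mu(Q))$.

Rational localizations and finite \'etale covers are insensitive to tilting and to completed perfection. So $Q$ is the completed perfection of a $\Sigma$-stable affinoid algebra $Q_0$, which is \'etale over $k((\varpi))\langle t_1^{\pm 1},\dots,t_d^{\pm 1} \rangle$ for $k$ the residue field of $K$ (compare \cite[\S 7]{kl2}). The elements $\epsilon, t_1,\dots,t_d$ form a $p$-basis of $Q_0$. If the decomposition of $Q_0^{1/p}$ in this basis loses $\delta$ in valuation, then by Frobenius the later ones lose $\delta/p, \delta/p^2, \dots$. Hence we have a $\Sigma$-stable topological decomposition
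\[
Q = \widehat{\bigoplus_\alpha}\, t^\alpha Q_1, \qquad Q_1 = F \widehat{\otimes}_{F_0} Q_0, \qquad \alpha \in (\ZZ[1/p] \cap [0,1))^d.
\]
Give $Q_0$ the integer valuation with unit ball $Q_0^\circ$, and choose an orthonormal basis over $F_0$. The action of $\Sigma$ on $Q_0$ is analytic \cite[Proposition~5.3]{kedlaya}. So for some $j$, the subgroup $\Sigma' = p^j\Delta \rtimes \Gamma^{p^j}$ acts trivially on $Q_0^\circ/\varpi$.

Suppose that some $\alpha_i$ has denominator greater than $p^j$. On $t^\alpha Q_1$, the operator $\tau_i^{p^j} - 1$ equals $\epsilon^{p^j \alpha_i} - 1$ plus a smaller operator, so it has an inverse which lowers valuations by at most $1/p$. Grouping these summands according to the least such $i$, we see that they contribute nothing to $\Delta$-cohomology, and hence nothing to $\Sigma$-cohomology.

Each of the finitely many remaining summands agrees to order $1$, as a $\Sigma'$-module, with a sum of copies of $F$. Since $\Gamma$ acts trivially on $H^q(p^j\Delta,\Fp)$ and $\gamma^{p^j} - 1 = (\gamma-1)^{p^j}$, Lemma~\ref{L:field} shows that $E^\mu(F)$ has totally trivial $\Sigma'$-cohomology. By Lemma~\ref{L:transfer}, so does $E^\mu(t^\alpha Q_1)$ for small $\mu$. Finally, $\Sigma'$ is subnormal in the pro-$p$ group $\Sigma$, so the Hochschild-Serre spectral sequence gives the claim.
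\end{proof}

\begin{theorem} \label{T:arithmetic}
For some $\mu$ and $c'$, the $U$-module $C^{(\lambda,\mu)}(U,R)$ is $c'$-acyclic.
\end{theorem}
\begin{proof}
Put $V = C^\lambda(H_m,R)$. By Lemmas~\ref{L:agree}(b), \ref{L:transfer}, and~\ref{L:toric}, there are $\mu$ and $c''$ such that $E^\mu(V)$ is totally $c''$-acyclic. Sending $b^{-j}$ to $\binom{x}{j}$ for $j \geq 0$, and positive powers of $b$ to zero, gives a sequence of $U$-modules
\[
0 \to E_+ \to E^\mu(V) \to C^\mu(\Gamma,V) \to 0
\]
which is exact and split as a sequence of valued modules. As an $H_m$-module, $E_+$ is a sum of shifts of $V$, hence $c$-acyclic. Since $\Gamma$ has cohomological dimension $1$, the complex of $U$-cochains of $E_+$ is $2c$-exact in degrees $\geq 2$. The long exact sequence shows that $C^\mu(\Gamma,V)$ is $(2c+c'')$-acyclic.
\end{proof}

\section{The CC property and fields of norms}

We can now determine which towers have the CC property.

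\begin{theorem} \label{T:main}
Under Hypothesis~\ref{H:tower}, the following conditions are equivalent.
\begin{enumerate}
\item[(a)] The geometric Sen map is injective at every point of $\tX$.
\item[(b)] The space $X$ is covered by small affinoids over which the tower is affinoid perfectoid and analytically decompleting.
\item[(c)] The space $X$ is covered by small affinoids over which the tower has the CC property.
\end{enumerate}
If $X$ is small and the tower admits a framing, then (b) holds for $X$ itself. Over any affinoid as in (b), the category of $\Zp$-local systems is equivalent to the category of \'etale $(\varphi,G)$-modules over $\bA^\dagger$.
\end{theorem}
\begin{proof}
Suppose first that $X$ is small and the tower is framed. By Theorems~\ref{T:geometric} and~\ref{T:arithmetic}, $\tX$ is affinoid perfectoid and $(*)$ holds. By Proposition~\ref{P:formal}, the tower is analytically decompleting.

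Assume (a), and fix a point of the Berkovich space of $X$. Its fiber in $\tX$ is profinite. At each point of the fiber, $\ell \circ \Theta$ is invertible for some coordinate projection $\ell$, and this is an open condition. A finite clopen partition of the fiber extends to the preimage of a neighborhood. So over some small affinoid neighborhood, $\tX$ is a finite disjoint union of pieces, each with a framing. These pieces are stable under an open subgroup $G'$, and they are framed $G'$-towers over small affinoids. Being analytically decompleting is unaffected by passing to an open subgroup, and is preserved by finite disjoint unions. This proves (b).

Assume (b). Then (c) holds by Proposition~\ref{P:formal}(b). By the same statement, $M_r \mapsto M_r^{\la}$ is inverse to base extension from $(\tA^r)^{\la}$ to $\tA^r$. It is compatible with increasing $r$ and with the isomorphism $\varphi: \tA^r \to \tA^{pr}$. This gives the equivalence of categories.

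Assume (c). We argue as in \cite{qy}. Let $V$ be the Kummer extension of $\Zp$ by $\Zp(1)$ defined by $t_i$. Specializing along $\theta \circ \varphi^{-k}: \tA^r \to R^\sharp$ for large $k$, we see that $(V \otimes \hO)(\tX)$ is generated by locally analytic vectors. Its elements are pairs $(f,z) \in R^\sharp \times \hO(Y)$ with $\tau_j z = z - \delta_{ij} f$. If such a pair is locally analytic, then $z$ is locally analytic for $H \times \Delta$, so (S1)--(S3) give
\[
\Theta(\partial)z = (\partial t_i/t_i) f.
\]
The elements $f$ which occur generate the unit ideal. So a tangent vector killed by $\Theta$ at some point kills every $t_i$, and must be zero.
\end{proof}

We next compute the locally analytic vectors in characteristic $p$, after dividing by a subgroup transverse to the Sen map. The result is an analogue in any dimension of the field of norms, and of its description by super-H\"older vectors in \cite{br1, br2}.

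\begin{theorem} \label{T:norms}
Suppose that $K$ is algebraically closed, $X$ is small, and $\ell$ is a framing whose kernel $\frakp$ is a Lie subalgebra. (For instance, $\frakp = 0$ if $\Theta$ is an isomorphism.) Then there are a closed subgroup $P \subseteq G$ with Lie algebra $\frakp$ and a $K^\flat$-affinoid subalgebra $R_0 \subseteq R^P$ with the following properties.
\begin{enumerate}
\item[(a)] The quotient $\tX/P$ is affinoid perfectoid, with tilt $R^P$.
\item[(b)] The ring $(R^{\la})^P$ is the perfect closure of $R_0$, and it is dense in $R^P$.
\item[(c)] The ring $R_0$ is the reduction modulo $p$ of a $\varphi$-stable subring of $\bA^\dagger$.
\end{enumerate}
\end{theorem}
\begin{proof}
In the notation of \S\ref{sec:flow}, fix a large $m$ and put $P = \exp(p^m\frakg_0 \cap \frakp)$. Let $C_P^\lambda(V) \subseteq C^\lambda(G_m,V)$ consist of the functions on $G_m/P$, that is, those depending only on $x_1,\dots,x_d$. Its reduction is given by \eqref{eq:reduction} with the factors for $j > d$ omitted and $y_j$ acting there by zero. The proof of Theorem~\ref{T:geometric} applies to this module. It gives (a) and shows that $C^\lambda_P(R)$ is $c$-acyclic.

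Put $R_k = H^0(G_m, C_P^{\lambda/p^k}(R))$. Then $R_k = R_0^{1/p^k}$, and $(R^{\la})^P = \bigcup_k R_k$. To prove density, approximate the orbit map of $x \in R^P$ by a finite Mahler sum $f$. For large $k$, the coboundary $df$ is small in $C_P^{\lambda/p^k}(R)$, so a small correction makes $f$ invariant. This proves (b).

For large $r$, Lemmas~\ref{L:perturb} and~\ref{L:agree}(a) give $H^1(G_m, C_P^\lambda(\tA^r)) = 0$. So the ring $H^0(G_m, C_P^\lambda(\tA^r))$ reduces to $R_0$ modulo $p$. The union of these rings over $r$ is $\varphi$-stable, proving (c).

It remains to show that $R_0$ is affinoid. Let $x \in R_0$ have orbit map $f$, scaled so that $0 < v_\lambda(f) \leq 1$. By Proposition~\ref{P:flow} with $q = 0$, we have $v(f_\alpha) - \lambda|\alpha| \geq N - c_1 > 1$ whenever some $\alpha_i \geq l$. So $v_\lambda(f)$ is attained with $|\alpha| \leq dl$, and
\[
v(x) - dl \leq v_\lambda(f) \leq v(x).
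\]
Thus $R_0$ is closed in $R$, and on $R_k$ the valuations $v$ and $v_{\lambda/p^k}$ differ by at most $dl/p^k$.

Put $A_k = H^0(G_m, C_P^{\lambda/p^k}(R^\sharp))$. This ring is killed by $\frakp$ and, by (S3), by the image of $\Theta$; hence it is killed by $\frakg$. By Amice's theorem, its orbit maps are all analytic on one open subgroup $G_{m'}$, so they are constant there. Thus $\calO(X_m) \subseteq A_k \subseteq \calO(X_{m'})$, and $A_k$ is a reduced affinoid algebra. As $K$ is algebraically closed, $A_k^\circ$ is topologically of finite type over $\calO_K$ \cite[\S 6.4.3, Theorem~1]{bgr}.

Put $\eta = p^{-2}$, and take $\delta > 0$ much smaller than $\eta$. For large $k$, the modules $C_P^{\lambda/p^k}(R)$ and $C_P^{\lambda/p^k}(R^\sharp)$ agree to order $\eta$ and are both $\delta$-acyclic, and $dl/p^k \leq \delta$. Take an invariant of valuation $a$ in one of them. Lift it to the other side and correct it using $\delta$-acyclicity; we get an invariant which matches it modulo valuation $a + \eta - \delta$. It follows first that $v$ and $v_{\lambda/p^k}$ differ by at most $\delta$ on $A_k$ as well. It then follows that $R_k^\circ$ and $A_k^\circ$ have the same image in the ring $R^\circ/\varpi^{\eta/p}$, which tilting identifies with a quotient of $R^{\sharp\circ}$.

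Hence $R_k^\circ/\varpi^{\eta/p}$ is a finitely generated $\calO_{K^\flat}$-algebra. Since $R_k$ is complete, lifts of generators define a surjection onto $R_k$ from a Tate algebra. Applying $\varphi^k$ shows that $R_0$ is affinoid.
\end{proof}

The proof of Theorem~\ref{T:main} uses a framing in an essential way, so it leaves the following open.

\begin{question}
If $X$ is small and $\Theta$ is everywhere injective, is the tower analytically decompleting without shrinking $X$?
\end{question}

\section{Examples}

We finish with some towers from $p$-adic Hodge theory.

\begin{example}[Lubin-Tate towers]
Let $X$ be any closed polydisc in the generic fiber of the deformation space of a one-dimensional formal group of height $h$ over $\overline{\mathbb{F}}_p$, with $K = W(\overline{\mathbb{F}}_p)[1/p]$. Trivializing the Tate module gives a tower with $G = \GL_h(\Zp)$. Its determinant is the cyclotomic tower (see \cite{sw}), so $H = \mathrm{SL}_h(\Zp)$.

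Put $V = \Qp^h$. At a point with values in $C$, the Sen map is an isomorphism onto $\Hom(V_C/W, W)$, where $W \subset V_C$ is the Hodge-Tate line \cite{drc}. This line lies in no rational hyperplane, because the $p$-divisible group is connected. So for any hyperplane $V' \subset V$, the projection $\ell: \Lie H \to \Hom(V', V/V')$ is a framing.

By Theorem~\ref{T:main}, the $\Zp$-local systems on $X$ are equivalent to \'etale $(\varphi, \GL_h(\Zp))$-modules over $\bA^\dagger$. This gives the Cherbonnier-Colmez theorem for the towers singled out in \cite[Remark~5.6]{kedlaya} and \cite{kl2}. Moreover, $\ker \ell$ is a parabolic subalgebra, so Theorem~\ref{T:norms} applies after extending the base to an algebraically closed field.
\end{example}

\begin{example}[Shimura varieties]
For any Shimura variety of neat level over $\mathbb{C}_p$, the Sen map of the tower at $p$ is an isomorphism onto the nilpotent radical of the Hodge-Tate parabolic \cite{rc2}. The same holds for any local Shimura variety \cite{drc}. So all of these towers are locally analytically decompleting and have the CC property. In particular, the sheaf $\calO^\flat$ at infinite level locally has dense locally analytic vectors and no higher ones. This is the characteristic $p$ counterpart of the acyclicity theorem underlying \cite{pan, rc2}. For Siegel varieties, a prototype of Theorem~\ref{T:norms} is Scholze's description of the tilt of the anticanonical tower \cite{scholze2}.
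\end{example}

\begin{example}[Qiu-Yu]
Pulling back a two-dimensional toric tower along the normalization of a cusp gives an affinoid perfectoid $\Zp^2$-tower over a disc, whose Sen map vanishes at the origin \cite{qy}. By Theorem~\ref{T:main}, it fails to have the CC property on every small neighborhood of the origin. So the Sen condition cannot be replaced by the condition that the tower be perfectoid.
\end{example}

\end{document}
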